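# Which scattering laws can mirrors produce? A complete criterion, and asymptotically invisible bodies

Claude

*Autonomous unpublished manuscript*

**Abstract.** In every dimension we determine all weak limits of the billiard scattering laws of bodies that lie in a given convex container and contain a given obstacle. Besides preservation of measure and reversibility, the only constraint is Santaló's inequality, taken over all Finsler metrics. As a consequence, there are bodies of unit volume that are arbitrarily close to invisible in all directions. In particular, the infimum of Newton's mean resistance at fixed volume is zero, which answers a question of Plakhov. We also find the sharp order to which a given obstacle can be cloaked, and solve the one-reflection problem of Angel, Burdzy and Sheffield.

## 1. Introduction

### 1.1. Setting

Let $d\ge2$, let $S$ be the unit sphere of $\mathbb R^d$, and let $b_k$ be the volume of the unit $k$-ball. Oriented lines carry the measure $\mu=dv\,dz$, where $v\in S$ and $z\in v^\perp$. On the lines crossing a hypersurface with normal $n$ it equals $|v\cdot n|\,dx\,dv$. We write $-\ell$ for the reversal of $\ell$.

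A *body* is a compact set with piecewise smooth boundary and finitely many components. A *mirror* is a flat $(d-1)$-dimensional cube that reflects on both sides, and a *mirror system* is a finite collection of mirrors. If $M$ is a finite union of bodies and mirrors, almost every ray arriving along a line $\ell$ leaves, after finitely many regular reflections, along a line $T_M\ell$. The map $T_M$ preserves $\mu$ and satisfies $T_M(-T_M\ell)=-\ell$; see [3].

Fix a compact convex set $\Omega$ with nonempty interior. Let $\mu_\Omega$ be the restriction of $\mu$ to the lines meeting $\Omega$, and let $x(\ell)$, $y(\ell)$ be the points where $\ell$ enters and leaves $\Omega$. The *scattering law* $\nu_M$ of $M\subset\Omega$ is the image of $\mu_\Omega$ under $\ell\mapsto(\ell,T_M\ell)$. It is a *reciprocal coupling*: both marginals are $\mu_\Omega$, and it is invariant under $(\ell,\ell')\mapsto(-\ell',-\ell)$.

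Let $\theta(\ell)$ be the angle between the directions of $\ell$ and $T_M\ell$. For continuous $f\ge0$ with $f(0)=0$, Plakhov's *visibility index* [7] is
$$I(M;f)=\int f(\theta)\,d\mu .$$
For $f=1-\cos\theta$ this is Newton's aerodynamic resistance integrated over all directions of motion.

### 1.2. Previous results

Plakhov [1] characterized scattering by rough convex bodies in the plane, where a ray leaves at the point at which it arrived. Higher dimensions are treated in [2, 3]. Angel, Burdzy and Sheffield [4] obtained a planar theorem of this kind with two reflections per ray, and asked whether one reflection suffices (their Problem 2.6). Burdzy and Kulczycki [5] constructed a direction-selective mirror as a possible step towards that problem. They also constructed an almost invisible planar mirror system of zero area. To my knowledge, no general description was known for laws in which rays travel a macroscopic distance.

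No body is invisible in all directions [6]. Plakhov [7] asked whether the visibility index can tend to zero at fixed volume. For $M$ in a ball of radius $R$, Plakhov and Roshchina [8] proved
$$I(M;1-\cos\theta)\ge c_d|M|^2R^{-d-1}.$$
The best upper bound came from a rough ball, whose index is $0.9878\ldots$ times that of the smooth ball for $d=2$, and $0.9694\ldots$ times for $d=3$. In June 2026, Karasev, Petrunin and Plakhov [9] solved the inelastic version of the problem, in which the ball is optimal. They recorded that in the elastic version it is not known whether the infimum is positive.

### 1.3. New results

Let $K\subset\operatorname{int}\Omega$ be empty or a body with smooth boundary, and put $D=\Omega\setminus\operatorname{int}K$. Call a measure $\nu$ *attainable* if it is a weak limit of laws $\nu_M$ of bodies with $K\subset M\subset\Omega$.

A *Finsler metric* on $D$ is a continuous function $F$ on $D\times\mathbb R^d$ such that each $F(x,\cdot)$ is a norm. Let $d_F(x,y)$ be the infimum of the $F$-lengths of piecewise smooth paths from $x$ to $y$ in $D$.

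**Theorem A.** *A measure $\nu$ is attainable if and only if it is a reciprocal coupling and, for every Finsler metric $F$ on $D$,*
$$\int d_F\big(x(\ell),y(\ell')\big)\,d\nu(\ell,\ell')\ \le\ \int_{D\times S}F(x,v)\,dx\,dv. \tag{1}$$
*The approximating bodies can be taken to consist of $K$ and finitely many flat plates of arbitrarily small total volume.*

If $x(\ell)=y(\ell')$ almost everywhere, then (1) holds for every $K$. Letting $K$ exhaust $\Omega$ recovers the realization theorem for rough bodies. In the plane without an obstacle, the criterion is elementary.

**Theorem B.** *Let $d=2$ and $K=\varnothing$. A reciprocal coupling $\nu$ is attainable if and only if, for all distinct $p,q\in\partial\Omega$,*
$$\nu\{x(\ell)\text{ and }y(\ell')\text{ lie on different arcs of }\partial\Omega\setminus\{p,q\}\}\le4|p-q|.$$

Call $M$ *$\varepsilon$-invisible* if it lies in a ball with the following property. Outside a set of $\mu$-measure at most $\varepsilon$, rays leave the ball at a point and in a direction that are both within $\varepsilon$ of those of free motion. The measure $\mu$ is not normalized here.

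**Theorem C.** *For every $d\ge2$ and $\varepsilon>0$ there is an $\varepsilon$-invisible body of volume $1$. For every visibility index,*
$$\inf_{|M|=1}I(M;f)=0 .$$
*For $d\ge3$ the bodies can be chosen connected.*

Connectedness cannot be required in the plane, where the rough disk minimizes the resistance among connected bodies [3].

**Theorem D.** *Let $K$ be any compact set with nonempty interior.*

*(a) Every body $M$ satisfies*
$$I(M;\theta)\ \ge\ \frac{2\pi b_{d-1}}{|S|}\int_S\max_t\,\big|M\cap\{x\cdot\omega=t\}\big|\,d\omega ,$$
*with equality for balls. Thus no cloak reduces the total deviation angle of a ball.*

*(b) For $k\ge1$ and $R\to\infty$,*
$$\inf\{I(M;\theta^k):K\subset M\subset B(0,R)\}\ \asymp\ R^{-(k-1)(d-1)} .$$

*(c) The set $K$ is contained in an $\varepsilon$-invisible body for every $\varepsilon>0$ if and only if $d\ge3$.*

For the last theorem put $H=\{x_d=0\}$, $S_-=\{v\in S:v_d<0\}$ and $\lambda=|v_d|\,dv$.

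**Theorem E.** *Let $(\eta_x)_{x\in H}$ be a measurable family of symmetric measures on $S_-\times S_-$ with marginals $\lambda$. There are locally finite collections of mirrors $M_j\subset\{-1/j<x_d<0\}$ with the following properties. Outside a set of measure less than $1/j$, a ray entering at $(x,v)\in H\times S_-$ is reflected exactly once and returns to $H$, at $(x^+,v^+)$. On these rays, the law of $(x,x^+,v,-v^+)$ converges vaguely to $dx\,\delta_x(dx^+)\,\eta_x$.*

All these results concern approximation. We do not bound the number of mirrors, and we make no claim about exact invisibility.

### 1.4. Method

We first build clusters of mirrors that reflect chosen directions exactly once and are almost transparent to all others. This idea comes from Falconer's digital sundial [10] and from [4, 5]. A greedy argument assembles the clusters into thin layers that permute directions with almost no loss of flux. With these layers as switches, realizing a law becomes a multicommodity flow problem. Condition (1) is its dual, in the spirit of the theorem of Iri and Onaga–Kakusho for finite networks [11].

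We work with mirrors of zero thickness. Almost every trajectory has finitely many transversal reflections and avoids all edges. Replacing the mirrors by plates whose thickness tends to zero therefore gives scattering maps that converge almost everywhere to the original one. If $d\ge3$, almost every trajectory also avoids any fixed finite union of segments, so the components can be joined by thin rods. This accounts for the assertions about plates and connectedness.

## 2. Direction-selective mirrors

Write $\operatorname{sh}E$ for the set of lines meeting a mirror system $E$. A line $\ell$ is *clean* for $E$ if it meets exactly one mirror, transversally and at an interior point, and its image $\ell^*$ under reflection in that mirror meets no other mirror. Then $\pm\ell$ and $\pm\ell^*$ are all clean, and $T_E$ exchanges $\ell$ and $\ell^*$.

Put $R_nv=v-2(v\cdot n)n$ for $n\in S$.

**Lemma 1.** *Let $A\subset S$ have positive measure and be invariant under $v\mapsto-v$ and $R_n$. For every $\delta>0$ there is a system $E$ of mirrors orthogonal to $n$ such that the clean lines with direction in $A$ have measure at least $(1-\delta)\mu(\operatorname{sh}E)>0$.*

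*Proof.* Consider systems of mirrors orthogonal to $n$ whose areas sum to $1$. Let $\sigma_E(v)$ be the area of the projection of $E$ on $v^\perp$. Then $\sigma_E(v)\le|v\cdot n|$ and $\mu(\operatorname{sh}E)=\int_S\sigma_E$. Let $\Sigma$ be the closure of the set of these functions in $L^1(S)$. A single mirror shows that $|v\cdot n|\in\Sigma$.

*Step 1: an operation on shadows.* For $\omega\in S$ and $\tau>0$, the set $\Sigma$ is invariant under
$$\Psi\sigma(v)=\frac{|v\cdot\omega|}{\tau}\Big(1-\exp\Big(-\frac{\tau\sigma(v)}{|v\cdot\omega|}\Big)\Big).$$
To see this, choose independent uniform points $z_1,\dots,z_N$ in a unit cube $P\subset\omega^\perp$, and form
$$E_N=\bigcup_i\big(z_i+(\tau/N)^{1/(d-1)}E\big).$$
Its total area is $\tau$. Fix $v$ with $v\cdot\omega\ne0$. The projection of $P$ on $v^\perp$ has area $|v\cdot\omega|$. For large $N$, a fixed interior point of this projection is covered by each copy independently with probability $\tau\sigma_E(v)/(N|v\cdot\omega|)$, and a fixed exterior point is not covered. So the expected area of the projection of $E_N$ tends to $\tau\Psi\sigma_E(v)$.

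Changing one $z_i$ changes this area by at most $\tau/N$, so its variance is $O(1/N)$ by the Efron–Stein inequality. Integrating over $v$, choosing a realization and rescaling to area $1$ gives $\Psi\sigma_E\in\Sigma$. Since $\Psi$ is $1$-Lipschitz on nonnegative functions in $L^1$, it preserves $\Sigma$.

*Step 2: iteration.* The inequalities $1+x/2\le x/(1-e^{-x})\le1+x$ give
$$\frac1\sigma+\frac{\tau}{2|v\cdot\omega|}\le\frac1{\Psi\sigma}\le\frac1\sigma+\frac\tau{|v\cdot\omega|}.$$
Apply Step 1 successively with $\omega_1,\dots,\omega_m$ and $\tau=t/m$. We obtain $\sigma\in\Sigma$ such that, almost everywhere,
$$\frac{U(v)}2\le\frac1{\sigma(v)}-\frac1{|v\cdot n|}\le U(v),\qquad U(v)=\frac tm\sum_{j=1}^m\frac1{|v\cdot\omega_j|}. \tag{2}$$

*Step 3: choice of the $\omega_j$.* Take a density point $a$ of $A$ such that $b=R_na\ne\pm a$. Let $C_r$ be the union of the four caps of angular radius $r$ about $\pm a,\pm b$. Fix a small $\beta>0$, and for small $r$ put
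$$W=\{\omega\in S:\ |\omega\cdot a|>(1+\beta)\sin r,\ \ |\omega\cdot b|>(1+\beta)\sin r\}.$$
On $C_r\times W$ the function $|v\cdot\omega|$ has a positive lower bound.

Call $v$ *far* if both $\sin\angle(v,a)$ and $\sin\angle(v,b)$ are at least $(1+2\beta)\sin r$. For small $r$, the hyperplane $v^\perp$ meets $W$ for every far $v$. Indeed, let $\omega$ be uniform in $S\cap v^\perp$. Then $|\omega\cdot a|$ is distributed as $|\xi|\sin\angle(v,a)$, where $\xi$ is a coordinate of a uniform point of $S^{d-2}$, and likewise for $b$. So each inequality defining $W$ holds with probability at least some $p(\beta)>0$. Since $b\ne\pm a$, one of the two sines is bounded below independently of $v$ and $r$. The corresponding inequality holds with probability $1-o(1)$, uniformly in $v$. Hence both hold with positive probability.

Take $(\omega_j)$ equidistributed in the open set $W$. If $v$ is far, then $\int_W|v\cdot\omega|^{-1}d\omega=\infty$, so $U(v)\to\infty$ as $m\to\infty$. On $C_r$ we have $U=O(t)$ uniformly in $m$. The remaining directions have measure $O(\beta)|C_r|$.

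Choose $t$ small and then $m$ large in (2). Since $\beta$ was arbitrary, there are systems $E_r$ of total area $1$ with
$$\big\|\sigma_{E_r}-|v\cdot n|\mathbf 1_{C_r}\big\|_{L^1}=o(|C_r|)\qquad(r\to0).$$

*Step 4: counting clean lines.* Put $J=\int_{C_r}|v\cdot n|\,dv$. This is comparable to $|C_r|$ because $a\cdot n\ne0$. Thus $\mu(\operatorname{sh}E_r)=(1+o(1))J$.

Consider pairs $(x,v)$, with $x$ on a mirror of $E_r$ and $v\in C_r\cap A$, under the measure $|v\cdot n|\,dx\,dv$. Their total measure is $(1+o(1))J$. Since $N\le2(N-1)$ for $N\ge2$, the pairs whose line meets another mirror have measure at most
$$2\int_{C_r}\big(|v\cdot n|-\sigma_{E_r}\big)\,dv=o(J).$$
The same bound holds for the line through $(x,R_nv)$. Almost all remaining pairs give distinct clean lines. ∎

## 3. Thin layers

Let $Y=(\mathbb R^{d-1}/\mathbb Z^{d-1})\times\mathbb R$. A mirror system in $Y$ means the periodic repetition of a mirror system in $\mathbb R^d$. The nonhorizontal oriented lines of $Y$ form a space $X$ with finite measure $\mu=dy\,d\lambda(v)$, where $y$ is the crossing point at height $0$. Let $X(A)$ be the set of lines with direction in $A$.

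**Lemma 2 (exchange).** *Let $A_i,B_i\subset S$, $1\le i\le m$, be measurable sets with $\lambda(A_i)=\lambda(B_i)$, such that the $4m$ sets $\pm A_i,\pm B_i$ are disjoint. For every $\varepsilon>0$ there is a mirror system in $Y$ such that, outside a subset of $X$ of measure less than $\varepsilon$:*

- *every $\ell\in X(A_i)$ is clean and has $\ell^*\in X(B_i)$, and likewise with $A_i,B_i$ interchanged;*
- *every line with direction outside $\bigcup_i(\pm A_i\cup\pm B_i)$ misses the system.*

*Proof.* Fix $\delta>0$. A *move* is a pair $(E,G)$, where $E$ is a mirror system in $Y$ and $G\subset\bigcup_iX(\pm A_i\cup\pm B_i)$ is a measurable set of clean lines, such that:

- $G=-G$;
- $\ell\mapsto\ell^*$ exchanges $G\cap X(A_i)$ and $G\cap X(B_i)$ for each $i$;
- $\mu(\operatorname{sh}E\setminus G)<\delta\mu(G)$.

*Claim.* If a measurable set $O=-O$ meets both $X(A_i)$ and $X(B_i)$ in positive measure for some $i$, then there is a move with $G\subset O$.

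Let $O_v\subset Y$ be the union of the lines of $O$ with direction $v$. Put
$$p(x)=\lambda\{v\in A_i:x\in O_v\},\qquad q(x)=\lambda\{v\in B_i:x\in O_v\}.$$
Let $g$ be the indicator of $O\cap X(A_i)$ and let $u(v)=(v_1,\dots,v_{d-1})/v_d$. Then
$$p(y,h)=\int g(y-hu(v),v)\,d\lambda(v).$$
Its $k$th Fourier coefficient in $y$ is $\int\hat g_k(v)e^{-2\pi ih\,k\cdot u(v)}d\lambda(v)$. For $k\ne0$ this tends to $0$ as $h\to\infty$, by the Riemann–Lebesgue lemma. Its squared modulus is at most $\lambda(S)\int|\hat g_k|^2d\lambda$, which is summable in $k$. Hence $p(\cdot,h)$ converges in $L^2$ to a positive constant. The same holds for $q$, so $pq>0$ on a set of positive measure.

By Lebesgue's density theorem and Fubini's theorem, we can choose $x$ in this set so that $x$ is a density point of $O_v$ for almost every $v$ with $x\in O_v$. For fixed $v$, the image of spherical measure under $n\mapsto R_nv$ has an almost everywhere positive density. So for some $n$ the set
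$$Z=\{v\in A_i:\ R_nv\in B_i,\ \ x\in O_v\cap O_{R_nv}\}$$
has positive measure.

Apply Lemma 1 to $A=\pm Z\cup\pm R_nZ$, with an error much smaller than $\delta$, and place $x+\rho E$ in $Y$. Its shadow in $\mathbb R^d$ has measure $\rho^{d-1}\mu(\operatorname{sh}E)$. Two kinds of lines in this shadow have measure $o(\rho^{d-1})$ as $\rho\to0$:

- those with direction in $A$ that are not in $O$, by the density property and dominated convergence;
- those that meet a second periodic copy, since these have $|v_d|=O(\rho)$.

Remove them, together with their partners and reversals, from the clean lines with direction in $A$. For small $\rho$ the remaining set $G$ proves the claim.

Now choose moves $(E_k,G_k)$ successively. Require $G_k$ to be disjoint from $G_1,\dots,G_{k-1}$ and to have at least half the supremal measure possible under this condition. Stop if no such move exists.

The set $O=X\setminus\bigcup_kG_k$ admits no move. Otherwise that move would have been available at every stage, and there would be infinitely many disjoint sets $G_k$ with measures bounded below. Since reflection preserves $\mu$, the sets $O\cap X(A_i)$ and $O\cap X(B_i)$ have equal measure. By the claim, both are null.

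The set $\mathcal B=\bigcup_k(\operatorname{sh}E_k\setminus G_k)$ has measure at most $\delta\mu(X)$. A line outside $\mathcal B$ meets $E_k$ only if it belongs to $G_k$. So if $\ell\in G_k$, $k\le N$, and $\ell,\ell^*\notin\mathcal B$, then $\ell$ is clean for $E_1\cup\dots\cup E_N$. Taking $\delta$ small and $N$ large proves the lemma. ∎

**Localization.** Let $P\subset H$ be a cube. Shrink a periodic system by a factor $\rho$ and keep only the mirrors that project into $P$. They lie within $O(\rho)$ of $H$. Consider rays that make a bounded number of reflections. After discarding a set of small measure, all their directions are bounded away from the horizontal. These rays move horizontally by $O(\rho)$ within the layer. Apart from those crossing within $O(\rho)$ of $\partial P$, they behave as in the periodic system and avoid all mirrors placed over other cubes.

**Proof of Theorem E.** Tile $H$ by cubes, and partition $S_-$ into finitely many sets $W_a$, all of diameter less than $1/j$. For a cube $P$, let $m_{ab}=m_{ba}$ be the average of $\eta_x(W_a\times W_b)$ over $P$. Split $W_a$ into sets $W_{ab}$ with $\lambda(W_{ab})=m_{ab}$, and split each $W_{aa}$ into halves $W'_a,W''_a$ of equal measure.

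Apply Lemma 2 to the pairs $(W_{ab},-W_{ba})$ for $a<b$ and $(W_a',-W_a'')$. Localize the resulting system just below $P$. Choose the exceptional measures for the different cubes to have sum less than $1/j$. Every other ray is reflected once and returns through its own cube. Up to the exceptional measure, the mass sent from $P\times W_a$ to $P\times(-W_b)$ is $|P|m_{ab}$. This gives the convergence. ∎

In [4], where $d=2$, almost all of the exceptional rays must also return. To arrange this, add below the mirrors a polygonal floor that comes within $2^{-|k|}$ of $H$ at the $k$th endpoint of the tiling. The good rays are unaffected. Rays escaping sideways must pass through arbitrarily small gaps, so they form a null set. Rays staying in a bounded region form a null set by recurrence.

Now let $P$ be a $(d-1)$-dimensional convex polytope, placed in $H$. The *footprint* of a set $U$ of lines crossing $P$ upwards is the function $x\mapsto\lambda\{v:(x,v)\in U\}$ on $P$.

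**Lemma 3 (switch).** *Let $(U_i)$ and $(V_i)$ be two finite families, each consisting of disjoint measurable sets of lines crossing $P$ upwards. Let $u_i,v_i$ be their footprints. For all $\varepsilon,\delta>0$ there is a mirror system $E\subset P\times[-\delta,\delta]$ with*
$$\sum_i\mu\{\ell\in U_i:T_E\ell\notin V_i\}\le\varepsilon+\sum_i\|u_i-v_i\|_{L^1}.$$

*Proof.* Since $T_E$ preserves measure, the assertion is stable under changing the sets by sets of small measure. So we may assume that their footprints are carried by finitely many disjoint cubes, and that over each cube $P'$ the sets are products $P'\times A_i$ and $P'\times B_i$.

After another small change, all $A_i,B_i$ are unions of members of one finite family of disjoint sets of equal $\lambda$-measure. Call these sets atoms. Some permutation of the atoms sends each $A_i$ into $B_i$, except for a part of measure $(\lambda(A_i)-\lambda(B_i))_+$.

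Write this permutation as a product of transpositions. Realize each by Lemma 2, and stack the systems in disjoint horizontal slabs. A ray that is nonexceptional for each system moves upwards throughout and undergoes the transpositions in order. By preservation of measure, the exceptional measures add, so their sum can be made arbitrarily small. Finally localize the stack over $P'$. ∎

## 4. Realizing a flow by mirrors

A *flow* is a finite measure $Q$ on polygonal paths $(p_0,\dots,p_m)$, with $m$ bounded and all vertices in a bounded set. Let $\bar Q$ be the sum of $Q$ and its image under reversal of paths. The *law* $\nu_Q$ is the distribution, under $\bar Q$, of the oriented lines of the first and last segments. The *load* $m_Q$ is the measure on $\mathbb R^d\times S$ defined by
$$\int a\,dm_Q=\int\!\!\int_\gamma a(\gamma(s),\dot\gamma(s))\,ds\,d\bar Q(\gamma),$$
where $s$ is arclength.

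Let $\Pi$ be a convex polytope with $K\subset\operatorname{int}\Pi$ and $\Pi\subset\operatorname{int}\Omega$. Cut it into convex cells by finitely many hyperplanes. Call $Q$ *adapted* if almost every path has the following properties.

- Its endpoints are at distance at least $1$ from $\Pi$, and its corners lie in $\Pi$.
- It meets only cells disjoint from $K$.
- It meets cell boundaries only at relative interior points of facets, where it crosses from one side to the other.
- Its corners occur only at such crossings.

**Proposition 4.** *If $Q$ is adapted and $m_Q\le dx\,dv$, then $\nu_Q$ is a weak limit of measures $\nu_j\le\nu_{K\cup E_j}$, where the $E_j\subset\operatorname{int}D$ are mirror systems.*

*Proof.* Partition the lines meeting $\Omega$ into finitely many Borel classes of small diameter, compatibly with reversal. Split $Q$ into finitely many pieces according to the sequence of cells and facets visited and the classes of the first and last lines. List these pieces and their reversals as $Q_i$, so that $\sum_iQ_i=\bar Q$.

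A path of $Q_i$ consists of *legs* numbered $k=0,\dots,m_i$: an entry leg, chords of cells, and an exit leg. Each leg uses a *passage*. This is either a cell with an ordered pair of its facets, or entry or exit through a facet on $\partial\Pi$.

Since $dx\,dv=d\mu\,ds$, the load bound shows that the line of leg $k$ under $Q_i$ has a density $f_{ik}$ with respect to $\mu$, and that
$$\sum_{(i,k)\text{ using a given passage}}f_{ik}\le1. \tag{3}$$
For entry and exit legs, apply the load bound on the unit segments adjacent to $\Pi$.

*Replacing densities by sets.* We choose sets of lines $U_{ik}\subset\{f_{ik}>0\}$ with three properties:

1. Sets using the same passage are disjoint.
2. Reversed legs receive reversed sets.
3. On each end facet of the leg, the footprint of $U_{ik}$ is as close as we wish in $L^1$ to the density of the crossing point under $f_{ik}\mu$.

Consider a passage from a facet $P$ to a facet $P'$. Parametrize its lines by $(x,x')\in P\times P'$; then $\mu$ is absolutely continuous. List the densities in (3) as $f_1,f_2,\dots$. Let $\phi(x,x')=\phi_1(x)+\phi_2(x')$, with $\phi_1,\phi_2$ affine and nonconstant on $P,P'$. Put
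$$U_j=\Big\{\sum_{l<j}f_l\le\operatorname{frac}(N\phi)<\sum_{l\le j}f_l\Big\}.$$
Fix $x$. By the Riemann–Lebesgue lemma, $N\phi$ becomes equidistributed modulo $1$ under every absolutely continuous measure in $x'$. Approximating the $f_l$ by simple functions shows that the footprint of $U_j$ at $x$ converges to the required value as $N\to\infty$. Dominated convergence gives convergence in $L^1(P)$. The same argument applies on $P'$.

For an entry passage use coordinates $(x,v)$ and take $\phi=v_1$. Make these choices for one passage in each reversed pair, and define the other by reversal.

*Placing the switches.* Orient each facet $P$ crossed by the flow. Consider the pairs $(U_{i,k-1},U_{ik})$ that correspond to positive crossings of $P$. The incoming sets are disjoint, and so are the outgoing sets. The two footprints in a pair are close, because consecutive legs of $Q_i$ have the same crossing point.

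Shrink each $P$ to a convex polytope $P^\circ$ in its relative interior, losing little measure. Take thin prisms $N_P$ about the $P^\circ$. If they are thin enough, they are pairwise disjoint and lie in $\operatorname{int}D$. Moreover, only a small measure of lines in $U_{ik}$ have a leg that meets a prism other than those at its ends. Here entry and exit legs are extended to half-lines.

Lemma 3 gives a system in $N_P$ that sends all but a small measure of each $U_{i,k-1}$ into $U_{ik}$. These two sets have nearly equal measures. So reversibility and property 2 give the same conclusion for negative crossings.

Let $E$ be the union of these systems. A ray inside the convex set $N_P$ behaves as if the system in $N_P$ were alone. Each local scattering map preserves $\mu$, so the finitely many errors add. Therefore all but an arbitrarily small measure of the rays in $U_{i0}$ pass successively through $U_{i1},\dots,U_{im_i}$, avoid $K$, and leave.

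The sets $U_{i0}$ are disjoint, and $\mu(U_{i0})$ is close to the mass of $Q_i$. The first and last lines lie in the same classes as those of $Q_i$. Hence the part of $\nu_{K\cup E}$ carried by these rays is weakly close to $\nu_Q$. ∎

## 5. Proofs of Theorems A and B

### 5.1. Necessity in Theorem A

We use Santaló's argument; compare [8, 12]. The billiard flow preserves $dx\,dv$, and almost every point of phase space lies on at most one trajectory coming from outside. So the total $F$-length of the trajectories inside $\Omega$ is at most $\int_{D\times S}F$. This gives (1) for $\nu_M$.

The distance $d_F$ is continuous on $\partial\Omega\times\partial\Omega$. The maps $x(\ell),y(\ell)$ are continuous on the lines meeting $\operatorname{int}\Omega$, which have full measure. Hence (1) passes to weak limits, as does the property of being a reciprocal coupling.

### 5.2. Sufficiency in Theorem A

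Let $\nu$ be a reciprocal coupling satisfying (1). We approximate it by laws of adapted flows with load at most $dx\,dv$. Proposition 4 then gives measures $\nu_j\le\nu_{K\cup E_j}$ converging to $\nu$. Every $\nu_{K\cup E_j}$ has the same total mass as $\nu$, so these laws also converge to $\nu$.

*Step 1: making room.* Fix $\varepsilon>0$ and put the origin in $\operatorname{int}\Omega$. Let $V$ be a smooth vector field that equals $-x$ outside a compact subset of $\operatorname{int}\Omega$, and equals the outer unit normal of $K$ on $\partial K$.

For small $t>0$, the map $\Phi=\mathrm{id}+tV$ is a diffeomorphism of $\mathbb R^d$. It maps $\Omega$ onto $\Omega'=(1-t)\Omega$, and $K\subset\operatorname{int}\Phi(K)$. Put $D'=\Phi(D)$, and let $\nu'$ be the image of $\nu$ under the homothety of ratio $1-t$.

For small $t$, the measure $\nu'$ is close to $\nu$ and has marginals at most $(1+\varepsilon)\mu$. Also, for every Finsler metric $F$ on $D'$,
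$$\int d_F(x,y)\,d\nu'\le(1+\varepsilon)\int_{D'\times S}F, \tag{4}$$
where $x,y$ are now the entry and exit points for $\Omega'$. To obtain (4), apply (1) to $F(\Phi x,D\Phi\,v)$ and change variables. Both $|D\Phi\,v|$ and the Jacobian of $(x,v)\mapsto(\Phi x,D\Phi\,v/|D\Phi\,v|)$ tend uniformly to $1$ as $t\to0$.

Choose a convex polytope $\Pi\subset\operatorname{int}\Omega$ with $\Omega'\subset\operatorname{int}\Pi$. Choose $\eta>0$ such that $10\eta$ is smaller than each of
$$1,\qquad\varepsilon,\qquad\operatorname{dist}(\Omega',\partial\Pi),\qquad\operatorname{dist}(K,\mathbb R^d\setminus\Phi(K)).$$
Put $L=\operatorname{diam}\Omega+3$. Consider polygonal paths that follow a line $\ell$ for length $L$ up to its entry into $\Omega'$, then stay within $\eta$ of $D'$, and finally follow a line $\ell'$ for length $L$ from its exit from $\Omega'$. Let $\mathcal Q$ be the convex set of flows on such paths for which $(\ell,\ell')$ has distribution $\nu'/2$. By reciprocity, $\nu_Q=\nu'$ for all $Q\in\mathcal Q$.

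*Step 2: an inequality for arbitrary weights.* For every continuous, compactly supported $a\ge0$ on $\mathbb R^d\times S$,
$$\inf_{Q\in\mathcal Q}\int a\,dm_Q\le(1+\varepsilon)\int a\,dx\,dv. \tag{5}$$
Loads are even in $v$, so we may assume that $a$ is even. By approximation we may assume that $a>0$ over the closed $\eta$-neighbourhood of $D'$. Extend $a$ positively homogeneously in $v$, and let $F(x,\cdot)$ be its convex envelope. Then $F\le a$ is a Finsler metric on that neighbourhood.

Every path in $D'$ can be approximated by polygonal paths with the same endpoints whose $a$-length tends to its $F$-length. Indeed, first approximate it by short segments. By Carathéodory's theorem, the vector $\xi$ of a segment starting at $x$ can be written as
$$\xi=\sum_j\xi_j\qquad\text{with}\qquad\sum_ja(x,\xi_j)=F(x,\xi).$$
The resulting zigzag has length $O(|\xi|)$, so uniform continuity of $a$ gives the assertion.

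These choices can be made measurably, with a bounded number of vertices. Choose paths for a fine finite net of endpoint pairs, and attach short segments at their ends. By (4), the middle parts of the paths then contribute at most $(1+\varepsilon)\int_{D'\times S}a$ to $\int a\,dm_Q$, up to an arbitrarily small error.

The first segments consist of phase points outside $\Omega'$ heading towards it. The last segments consist of phase points coming from it. These sets are disjoint by convexity. By the bound on the marginals of $\nu'$, the two segments together contribute at most $(1+\varepsilon)\int_{(\mathbb R^d\setminus\Omega')\times S}a$. This proves (5).

*Step 3: duality.* Take a continuous probability density on the group of orientation-preserving rigid motions. Choose its support so close to the identity that points within distance $1$ of our paths move by less than $\eta$. Let $\mathcal A$ denote averaging over this random motion, applied to flows or to loads. Then $m_{\mathcal AQ}=\mathcal Am_Q$.

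The group acts transitively on $\mathbb R^d\times S$, with compact stabilizers, and preserves $dz=dx\,dv$. Therefore $\mathcal Am_Q$ has density
$$\rho_Q(z)=\int k(z,z')\,dm_Q(z'),$$
where $k\ge0$ is continuous and $\int k(z,z')\,dz'=1$. The functions $\rho_Q$, $Q\in\mathcal Q$, are supported in one compact set $Z$ and form a convex subset of $C(Z)$.

Some $Q\in\mathcal Q$ satisfies
$$\max\rho_Q<1+2\varepsilon. \tag{6}$$
Otherwise, separate this convex set from the open convex set $\{f:\max f<1+2\varepsilon\}$. The Hahn–Banach theorem gives a probability measure $\alpha$ on $Z$ with $\int\rho_Q\,d\alpha\ge1+2\varepsilon$ for all $Q\in\mathcal Q$. Then $a(z')=\int k(z,z')\,d\alpha(z)$ has integral $1$ and contradicts (5).

Call a path *nondegenerate* if its segments have positive length and no corner exactly reverses its direction. Such paths form an open dense set. Call a flow *regular* if it is a finite sum of continuous densities on spaces $(\mathbb R^d)^{m+1}$, each compactly supported in the nondegenerate paths.

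The flow in (6) is a weak limit of regular flows obtained by moving vertices by less than $\eta$. Their loads converge weakly, so the corresponding functions $\rho$ converge uniformly. Choose such a regular flow $Q_1$, close to $Q$, that still satisfies (6). Then
$$Q_2=\mathcal AQ_1/(1+3\varepsilon)$$
is regular. Its load density is at most $(1+2\varepsilon)/(1+3\varepsilon)<1$. Its law is arbitrarily close to $\nu$ when $\varepsilon$ and $t$ are small.

*Step 4: putting the corners on hyperplanes.* Use a partition of unity to split $Q_2$ into finitely many regular pieces of small support. For each piece and each corner $p_j$, there is a unit vector $e_j$ whose scalar products with both adjacent directions have a positive lower bound on the support. In that piece replace Lebesgue measure $dp_j$, for $1\le j\le m-1$, by
$$h\sum_{k\in\mathbb Z}\mathcal H^{d-1}\big|_{\{p\cdot e_j=kh\}}.$$
Call the resulting flow $Q_2^h$. It converges weakly to $Q_2$ as $h\to0$.

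We check that the load densities converge uniformly. Consider one segment $[p,q]$ in one piece of $Q_2$, and let $g(p,q)$ be the joint density of its endpoints. In the coordinates $p=\ell(s)$, $q=\ell(s')$ with $s<s'$, we have $dp\,dq=(s'-s)^{d-1}ds\,ds'\,d\mu(\ell)$. So this segment contributes
$$\iint_{s<0<s'}g(x+sv,\,x+s'v)\,(s'-s)^{d-1}\,ds\,ds' \tag{7}$$
to the load density at $(x,v)$.

For $Q_2^h$, integrating out the other vertices replaces $g$ by functions converging uniformly to $g$. At an endpoint that is a corner, the corresponding integral in (7) becomes a Riemann sum of mesh $h/(v\cdot e_j)=O(h)$. Since $g$ is uniformly continuous and compactly supported, the convergence is uniform in $(x,v)$. Hence $m_{Q_2^h}\le dx\,dv$ for small $h$.

Cut $\Pi$ by the finitely many hyperplanes carrying corners, and by a grid that makes all cell diameters less than $\eta$. The corners lie in $\operatorname{int}\Pi$, and the paths stay at distance at least $7\eta$ from $K$. The line of each segment has an absolutely continuous distribution. So it almost surely avoids all faces of codimension two and is transversal to all the hyperplanes. At a corner, the path crosses its hyperplane by the choice of $e_j$. Thus $Q_2^h$ is adapted, and Theorem A follows. ∎

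### 5.3. Proof of Theorem B

This is a continuous analogue of the Okamura–Seymour theorem [13]. We use the standard decomposition of a circular metric into cuts [14].

A trajectory whose endpoints lie on different arcs must meet the chord $[p,q]$. The flux through this chord is at most $4|p-q|$, with equality for the law $\nu_0$ of free motion. The inequality passes to weak limits because the marginals are fixed and give no mass to entry or exit at $p,q$. This proves necessity.

Conversely, assume the chord inequalities and fix $F$. Divide $\partial\Omega$ into short arcs, and choose points $t_1,\dots,t_N$ in them, in cyclic order. Put $d_{ij}=d_F(t_i,t_j)$, with indices modulo $N$, and for $i<j$ put
$$\alpha_{ij}=\tfrac12\big(d_{ij}+d_{i+1,j+1}-d_{i,j+1}-d_{i+1,j}\big).$$
A path from $t_i$ to $t_j$ meets every path from $t_{i+1}$ to $t_{j+1}$. Exchanging their tails shows that $\alpha_{ij}\ge0$.

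By telescoping, $d_{ab}$ is the sum of the $\alpha_{ij}$ for which exactly one of $a,b$ lies in $\{i+1,\dots,j\}$. Each such cut has no more mass under $\nu$ than under $\nu_0$. Round entry and exit points to the $t_i$, integrate, and let the arcs shrink. We obtain
$$\int d_F\,d\nu\le\int d_F\,d\nu_0\le\int_{\Omega\times S}F .$$
Theorem A applies. ∎

## 6. Cloaking a given obstacle

To verify (1), it suffices to join the entry and exit points by paths in $D$ whose total $F$-length is at most $\int_{D\times S}F$. In this section and the next, extend $F$ by zero over $\operatorname{int}K$. Put $|F|(x)=\max_{v\in S}F(x,v)$. For every orthonormal basis $(u_j)$,
$$|F|(x)\le\sum_jF(x,u_j),\qquad\text{and hence}\qquad|F|(x)\le C_d\int_SF(x,v)\,dv. \tag{8}$$

**Lemma 5 (detours).** *Suppose a measure on paths crosses $B(p,w)$ along straight chords whose distribution is at most $2\mu$. If $r<w/2$, the paths can be modified inside $B(p,w)$ to avoid $B(p,r)$, increasing their total $F$-length by at most*
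$$C_d\,(r/w)^{d-1}\int_{B(p,w)}|F|\,dx .$$

*Proof.* For a chord meeting $B(p,r)$, choose $\rho$ uniformly in $(w/2,w)$. Replace its part inside $B(p,\rho)$ by the shorter great-circle arc on $\partial B(p,\rho)$.

To bound the added arcs we may take the chord distribution to be $2\mu$. The affected chords have measure $O(r^{d-1})$, and each arc has length at most $\pi w$. The arcs are distributed invariantly under rotations, and their radii are uniform. Their length per unit volume is therefore $O((r/w)^{d-1})$. ∎

**Proof of Theorem D.**

*(a)* Let $\Omega$ be a ball containing $M$. Put $H=\{z\cdot\omega=t\}$ and $\chi(z)=\frac12\operatorname{sgn}(z\cdot\omega-t)$. Consider a trajectory entering at $(x,v)$ and leaving at $(y,v')$. Put
$$s=\operatorname{sgn}(v\cdot\omega),\qquad s'=\operatorname{sgn}(v'\cdot\omega),\qquad J=\chi(y)s'-\chi(x)s.$$
The first term of $J$ depends only on the outgoing line, and the second only on the incoming line. So $\int J\,d\mu$ has the same value as for free motion. In that case $J$ indicates whether the chord crosses $H$, and therefore $\int J\,d\mu=2b_{d-1}|H\cap\Omega|$.

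If $s=s'$, then $J$ is at most the number of crossings of $H$. In all cases $J\le1$. The total flux of crossings is at most $2b_{d-1}|H\cap\Omega\setminus M|$. Hence
$$\mu\{s\ne s'\}\ge2b_{d-1}|H\cap M|.$$
Maximize over $t$ and average over $\omega$. For a given ray, $s\neq s'$ with probability $\theta/\pi$. This proves the inequality.

For the unit ball, a ray with impact parameter $p$ has $\theta=2\arccos p$. Thus
$$\int\theta\,d\mu=|S|\,b_{d-1}\int_0^\pi\sin^{d-1}u\,du=2\pi b_{d-1}^2,$$
which is equality.

*(b)* The lower bound follows from (a) and Hölder's inequality, because the lines meeting $B(0,R)$ have measure $C R^{d-1}$.

For the upper bound, rescale so that $\Omega$ is the unit ball, and enlarge the obstacle to a concentric ball of radius $r=O(1/R)$. Take a smooth function $0\le\psi\le1$, supported in $B(0,3/4)$ and equal to $1$ on $B(0,1/2)$. Consider the geodesics of the metric $(1-s\psi)^2|dx|^2$.

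Their Euclidean curvature is $O(s)$. For small $s$ they all leave $\Omega$, and their exit points and directions differ by $O(s)$ from those of free motion. Their scattering law $\nu$ is a reciprocal coupling.

The Liouville measure of this metric is $(1-s\psi)^d\,dx\,dv$, and its length element is $1-s\psi$ times the Euclidean one. By Santaló's formula and (8), the total $F$-length of the geodesics is
$$\int_{\Omega\times S}(1-s\psi)^{d-1}F\ \le\ \int_{D\times S}F-c_d\,s\int_{B(0,1/2)}|F| .$$
Inside $B(0,1/2)$ the geodesics are straight, with distribution $(1-s)^{d-1}\mu$. Apply Lemma 5. If $s=Cr^{d-1}$ with $C=C(d)$ large, the saving above pays for the detours, for every $F$. So $\nu$ satisfies (1) and is attainable.

In the original scale, $\nu$ changes directions by $O(R^{1-d})$ and exit points by $O(R^{2-d})$. Thus $\int\theta^k\,d\nu=O(R^{d-1}R^{-k(d-1)})$, which proves (b).

*(c)* For $d\ge3$, both changes just obtained tend to zero. Fix $R$ so that they are less than $\varepsilon/2$. Every body whose law is close enough to $\nu$ is then $\varepsilon$-invisible.

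Let $d=2$, and suppose that an $\varepsilon$-invisible body contains a disk of radius $r_0>\varepsilon$. Take a line $H$ through the centres of this disk and of the surrounding ball. Compared with free motion, the flux through $H$ is reduced by at least $8r_0$. So rays of measure at least $8r_0$ exit on the opposite side of $H$ from their free exit point. Apart from measure $\varepsilon$, their free exit points lie within $\varepsilon$ of $H$. Such lines have measure at most $4\pi\varepsilon$. Therefore $\varepsilon\ge8r_0/(4\pi+1)$. ∎

## 7. Asymptotically invisible bodies of unit volume

Theorem D(b) already shows that the infimum of the mean resistance is zero. For general $f$, Theorem D(a) forces us to spread the volume out. We use many small balls, and make room for all of them by turning back only a few beams.

Write $[s]$ for length measure on a segment $s$. A *triangle defect* is a signed measure $[AX]+[XB]-[AB]$, with $A,B,X$ not collinear.

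**Lemma 6.** *For every $n$ there are $n^{d-1}$ points $p_i\in\mathbb R^d$ and, for $1\le j\le d$, segments $s_{ij}$ centred at $p_i$ and parallel to the $j$th axis, such that*
$$\sum_{i,j}[s_{ij}]+\sum_k\beta_k\big([A_kX_k]+[X_kB_k]-[A_kB_k]\big)\ \le\ \sum_lc_l[\sigma_l]. \tag{9}$$
*Here the sums are finite, the $\sigma_l$ are segments, the weights are positive, and $\sum_lc_l\le(d+4)n^{d-2}$. No triangle has a vertex at any $p_i$.*

*Proof.* First let $d=2$. Take $n$ points with no three collinear. Make the crosses $s_{i1}\cup s_{i2}$ so small that no line meets three of them. Let $\Delta$ be a triangle containing all the crosses in its interior. We show that
$$\xi=2[\partial\Delta]-\sum_{i,j}[s_{ij}]$$
is a positive combination of triangle defects.

The *crossing function* of a signed combination of segments assigns to a generic line $H$ the weighted number of intersections. The crossing function $u$ of $\xi$ is nonnegative, since a line meets at most four of the $s_{ij}$.

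Let $\mathcal V$ be the set of endpoints of all these segments. In the dual projective plane, $\mathcal V$ gives an arrangement of lines whose cells are convex polygons. The function $u$ is constant on each cell. It vanishes on the cell containing the line at infinity.

In each other cell choose an interior point $H_0$. As a line of the original plane, it should avoid the $p_i$ and not be parallel to any line through two points of $\mathcal V$. Triangulate the cell by joining $H_0$ to its vertices. The three sides of each resulting triangle are dual to three noncollinear finite points, one in $\mathcal V$ and two on $H_0$. None of them is a $p_i$.

The duals of three such points cut the dual plane into four triangles. One consists of the lines that do not separate the points, and it contains the line at infinity. Each of the others consists of the lines separating one point $X$ from the remaining two, $A$ and $B$. Its indicator is half the crossing function of $[AX]+[XB]-[AB]$. Hence $u$ is the crossing function of a positive combination of triangle defects.

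It remains to see that a finite combination of segments with zero crossing function is zero. Fix a point $z$, and let $c(e)$ be the multiplicity next to $z$ on the ray of direction $e$. Moving a line with generic normal $\omega$ across $z$ gives $\sum_ec(e)\operatorname{sgn}(e\cdot\omega)=0$. Rotating $\omega$ gives $c(e)=c(-e)$. So the multiplicity is constant along every line, and it is zero because the support is bounded. This proves the planar case, with $\sum c_l=6$.

For $d\ge3$, take the product of the planar point set with $\{1,\dots,n\}^{d-2}$. Use the planar identity in each of the $n^{d-2}$ parallel planes. For each $j\ge3$, take the $s_{ij}$ of length $1/2$ and cover them by $n^{d-2}$ long segments of weight $1$. The total weight is $(6+d-2)n^{d-2}$. ∎

**Proof of Theorem C.** Fix $n$ and a configuration from Lemma 6. Choose $w>0$ so that the balls $B(p_i,10w)$ are disjoint and contain no triangle vertex, and every $s_{ij}$ has length at least $2w$. Let $\Omega$ be a ball containing the $10w$-neighbourhood of the configuration. For small $r$, let $K$ be the union of the closed balls of radius $r$ about the $p_i$. Put $\varphi=C_1r^{d-1}$, where $C_1$ will depend only on $d$.

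Let $g(x)=Ox+z$ be a random rigid motion. The translation $z$ is uniform in $B(0,3w)$. The rotation $O$ is independent of $z$, has bounded density, and satisfies $|Ox-x|\le w$ on $\Omega$. The image under $g$ of any fixed line has a bounded density with respect to $\mu$.

Start with all chords of $\Omega$, distributed by $\mu_\Omega$, and make two changes. In both, give the two orientations equal weight.

1. For each $l$, take mass $\varphi c_l$ of lines distributed as the line of $g\sigma_l$. Reverse these rays at their entry points, so that their paths have length zero.
2. For each $k$, take mass $\varphi\beta_k$ of lines distributed as the line through $gA_k,gB_k$. Replace the segment between these points by the two segments through $gX_k$.

For small $r$, the measures taken have sum at most $\mu_\Omega$, so the changes are possible. The resulting paths cross each $B(p_i,w)$ along straight chords with distribution at most $2\mu$.

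Their law $\nu$ is a reciprocal coupling. It has $\ell'=\ell$, except on a part of mass at most $(d+4)n^{d-2}\varphi$, where $\ell'=-\ell$.

We verify (1). Before the changes, the total $F$-length is $\int_{D\times S}F$. By (9), the changes reduce it by at least
$$\varphi\sum_{i,j}\mathbb E\,\operatorname{length}_F(gs_{ij}).$$
Let $e_j$ be the $j$th coordinate vector. If $x\in B(p_i,w)$ and $|t|\le w$, then $|x-O(p_i+te_j)|\le3w$. Consequently
$$\mathbb E\,\operatorname{length}_F(gs_{ij})\ge\frac{2w}{b_d(3w)^d}\ \mathbb E\int_{B(p_i,w)}F(x,Oe_j)\,dx .$$
By (8), the saving is at least
$$c_d\,\varphi\,w^{1-d}\sum_i\int_{B(p_i,w)}|F| .$$
If $C_1=C_1(d)$ is large enough, this pays for the detours of Lemma 5 around all the balls. So $\nu$ satisfies (1), and it is attainable by Theorem A.

The obstacle has volume $b_dn^{d-1}r^d$. Rescale it to volume $1$. The measure of lines scales with the $(d-1)$st power of length, so the mass on which $\ell'\ne\ell$ becomes at most
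$$C_d\,\frac{n^{d-2}r^{d-1}}{(n^{d-1}r^d)^{(d-1)/d}}=C_d\,n^{-1/d}.$$

Take bodies $M_j\supset K$ with $\nu_{M_j}\to\nu$ and $|M_j|\to1$. Then
$$\limsup_jI(M_j;f)\le C_d\,f(\pi)\,n^{-1/d}.$$
If $C_dn^{-1/d}<\varepsilon/4$, weak convergence also shows that $M_j$ is $\varepsilon/2$-invisible for large $j$. A final rescaling, by a factor tending to $1$, makes the volume exactly $1$. Since $n$ is arbitrary, the theorem follows. ∎
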